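\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=black,citecolor=black,linktocpage]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\nn}{\operatorname{nn\text{-}rank}}
\newcommand{\psd}{\operatorname{psd\text{-}rank}}
\newcommand{\sep}{\operatorname{sep\text{-}rank}}
\newcommand{\puri}{\operatorname{puri\text{-}rank}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\err}{\operatorname{err}}
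\newcommand{\NP}{\mathsf{NP}}
\newcommand{\ZPP}{\mathsf{ZPP}}
\newcommand\demo{\leavevmode\unskip\penalty9999\hbox{}\nobreak\hfill\quad\hbox{$\triangle$}}

\begin{document}

\title{Positive tensor ranks are hard to approximate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the ranks of positive tensor decompositions cannot be approximated efficiently. Unless $\NP=\ZPP$, no polynomial-time algorithm approximates the nonnegative rank or the positive semidefinite rank of an $N\times N$ matrix within a factor $2^{(\log N)^{1-\epsilon}}$, for any $\epsilon>0$. This remains true if the algorithm may perturb the matrix by an inverse polynomial amount. If one-way functions exist, the factors improve to $N^{1/2-\epsilon}$ and $N^{1/4-\epsilon}$, respectively. The proof shows that a nonnegative factorisation of size $r$ can store about $r^2$ bits and not many more, and a positive semidefinite one about $r^4$ bits. It then encodes a constraint satisfaction problem in the number of bits that have to be stored. Finally, we extend the first hardness result to the separable rank and the purification rank, on every connected weighted simplicial complex with a free group action.
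\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Many tensors that arise in applications are positive: a joint probability distribution has nonnegative entries, and a mixed quantum state is a positive semidefinite (psd) operator. One then looks for decompositions from which this positivity can be read off term by term. For a matrix $M$ with nonnegative entries there are two basic ways of doing so. One may write
$$M_{xy}=\sum_{\alpha=1}^r a_\alpha(x)\,b_\alpha(y)$$
with nonnegative numbers $a_\alpha(x),b_\alpha(y)$, or
$$M_{xy}=\tr(A_xB_y)$$
with psd matrices $A_x,B_y$ of size $r$. The least possible values of $r$ are the \emph{nonnegative rank} and the \emph{psd rank} of $M$. They govern the size of linear and semidefinite lifts of polytopes \cite{Ya,GPT}, and the classical and quantum resources needed to generate a correlation \cite{JSWZ}; see \cite{FGPRT} for a survey. Their quantum counterparts, the separable rank and the purification rank, are the bond dimensions of locally positive descriptions of mixed states \cite{DSPC}.

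De las Cuevas, Hoogsteder Riera and Netzer \cite{DHN} placed these ranks in a common framework, where the summation indices sit on a weighted simplicial complex $\Omega$ and the decomposition is invariant under a group $G$. They asked for the computational complexity of finding optimal decompositions, and for the hardness of approximate ones.

For exact computation, the answer is known already for matrices. Vavasis \cite{Va} showed that the nonnegative rank is $\NP$-hard, Arora, Ge, Kannan and Moitra \cite{AGKM} gave lower bounds under the exponential time hypothesis, and Shitov \cite{Sh16,Sh17} proved that both ranks are complete for the existential theory of the reals. A related obstruction for purifications of matrix product operators is due to Kliesch, Gross and Eisert \cite{KGE}. These results do not exclude finding a decomposition that is, say, twice as large as necessary, which would be good enough for most purposes. Strong inapproximability is known for the Boolean rank \cite{CHHK}, which only sees the support of $M$, but it does not carry over, since a nonnegative factorisation must also reproduce the values of the entries. There are also recent exponential lower bounds on the psd rank of specific families of matrices \cite{OA,KL}, which do not address the algorithmic problem. We are not aware of any earlier result that rules out all constant approximation factors, for either rank. This leads to the question: \emph{Can the positive ranks be approximated efficiently, at least if one may also perturb the tensor slightly?}

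Our main result is that they cannot (Theorem~\ref{thm:main}). Unless $\NP=\ZPP$, neither the nonnegative rank nor the psd rank of an $N\times N$ matrix can be approximated within the almost polynomial factor
$$2^{(\log N)^{1-\epsilon}},$$
even if every entry may be changed by $1/(4N)$. Assuming the existence of one-way functions, we obtain the polynomial factors $N^{1/2-\epsilon}$ and $N^{1/4-\epsilon}$ (Theorem~\ref{thm:crypto}). The main result extends to all four positive ranks of \cite{DHN}, for every connected complex and every free group action (Corollary~\ref{cor:complex}).

The idea is to regard a positive factorisation as a memory. Given two sets of binary strings, consider the matrix of Hamming distances between them, multiplied by a constant and shifted by $-1$. A factorisation of this matrix contains a rule that tells the two sets apart. We show that a nonnegative factorisation of size $r$ can hold a look-up table with about $r^2$ entries, and a psd factorisation one with about $r^4$ entries, and that neither can hold much more. Because the exponents in the upper and lower bounds agree, a gap in the required memory becomes a gap in the rank.

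Several ingredients have their origin elsewhere. Shifted distance matrices were linked to circuit size by Hrube\v{s} \cite{Hr}; see also \cite{GJW}. The quadratic saving for tables is a version of a construction of Hrube\v{s} and Talebanfard \cite{HT}. The bound on the memory follows the discretisation arguments of Rothvo\ss{} \cite{Ro} and of Bri\"et, Dadush and Pokutta \cite{BDP}. The gap in memory is produced by the secret sharing reduction that Hirahara \cite{Hi} introduced for the hardness of learning, here in a form where decoding takes only logarithmically many look-ups. We prove everything we need from these works. The main result relies only on the PCP theorem of \cite{DFKRS}.

In Section~\ref{sec:ranks} we introduce the ranks and the matrices that we work with, and in Section~\ref{sec:ineq} we bound these ranks from above and below. Section~\ref{sec:hard} contains the reduction and the main result. In Section~\ref{sec:complex} we pass to invariant decompositions on simplicial complexes, and Section~\ref{sec:outlook} gives conclusions and open problems.

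\section{Positive ranks and Hamming matrices}\label{sec:ranks}

We define the two matrix ranks and their approximation in Section~\ref{ssec:ranks}, and the matrices used in all our reductions in Section~\ref{ssec:hamming}. Logarithms are to base $2$.

\subsection{Positive ranks}\label{ssec:ranks}

\begin{definition}\label{def:ranks}
Let $M$ be a matrix with nonnegative entries.

(i) $\psd(M)$ is the least $r$ for which there are complex psd matrices $A_x,B_y$ of size $r$ with $M_{xy}=\tr(A_xB_y)$ for all $x,y$. Requiring these matrices to be diagonal defines $\nn(M)$.

(ii) For $\eta\geq0$, we write $\nn^\eta(M)$ and $\psd^\eta(M)$ for the minimum of the respective rank over all nonnegative $M'$ with $|M'_{xy}-M_{xy}|\leq\eta$ for all $x,y$.

(iii) A \emph{$\gamma$-approximation} of the nonnegative rank is a polynomial-time algorithm which, given a nonnegative integer matrix $M$ of size $N\times N$, returns a number $R$ with
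$$\nn^{1/(4N)}(M)\ \leq\ R\ \leq\ \gamma(N)\cdot\nn(M).$$
A $\gamma$-approximation of the psd rank is defined in the same way.
\demo\end{definition}

\begin{remark}\label{rem:basic}
(i) Every approximation algorithm in the usual sense is a $\gamma$-approximation. So is every algorithm that factorises some nearby matrix with size at most $\gamma(N)$ times the rank of $M$.

(ii) We have $\psd(M)\leq\nn(M)$. Both ranks are subadditive. Neither increases under positive scaling, under deleting or repeating rows and columns, or under adding zero rows and columns.

(iii) A nonnegative matrix with at most $r$ distinct rows, or at most $r$ distinct columns, has nonnegative rank at most $r$.

(iv) Suppose that each row of $M$, as a function of $y$, is a sum of squares of functions from the span of real functions $\phi_1,\ldots,\phi_r$. Then $\psd(M)\leq r$: take for $A_x$ the Gram matrix of the sum of squares, and $B_y=(\phi_i(y)\phi_j(y))_{i,j}$.
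\demo\end{remark}

\subsection{Hamming matrices}\label{ssec:hamming}

We denote the Hamming distance of two binary strings by $d(x,y)$. For a function $f$ on strings we set
$$\delta_f(x,y):=\begin{cases}1 & \text{if } f(x)\neq f(y)\\ 0&\text{otherwise.}\end{cases}$$
For the $i$-th coordinate function we write $\delta_i$, so that $d=\sum_i\delta_i$. If $f$ takes two values, then $\delta_f$ and $1-\delta_f$ have nonnegative rank at most $2$.

\begin{definition}\label{def:hamming}
Let $X_+$ and $X_-$ be two lists, each of $N$ strings from $\{0,1\}^w$, such that no string occurs in both. Let $C$ be a positive integer.

(i) The associated \emph{Hamming matrix} is the nonnegative $N\times N$ matrix
$$M_{xy}:=C\cdot d(x,y)-1\qquad(x\in X_+,\ y\in X_-).$$

(ii) A \emph{classifier} is a function $h\colon\{0,1\}^w\to\{\pm1\}$. It \emph{separates} the lists if it equals $+1$ on $X_+$ and $-1$ on $X_-$.
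\demo\end{definition}

\begin{remark}
A Hamming matrix has ordinary rank at most $w+1$, and for $C\geq2$ all its entries are positive. Neither the ordinary rank nor the support will therefore be of any use for our lower bounds.
\demo\end{remark}

\section{Some inequalities for Hamming matrices}\label{sec:ineq}

In Section~\ref{ssec:upper} we turn circuits and look-up tables into factorisations. In Section~\ref{ssec:lower} we go in the opposite direction, and turn a small factorisation into a classifier with a short description.

\subsection{From classifiers to factorisations}\label{ssec:upper}

If a bit $f$ is a function of two bits $f'$ and $f''$, then
\begin{equation}\label{eq:gate}
\delta_{f'}+\delta_{f''}-\delta_f\geq0\quad\text{and}\quad\nn(\delta_{f'}+\delta_{f''}-\delta_f)\leq4,
\end{equation}
since this matrix has at most four distinct rows. Summing over the gates of a circuit gives the following bound, which goes back to \cite{Hr}.

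\begin{proposition}\label{prop:circuit}
Assume that $X_+$ and $X_-$ are separated by a circuit with $s$ gates of fan-in two. Then the Hamming matrix with $C=2^s$ has nonnegative rank at most $4s+2w$.
\end{proposition}
\begin{proof}
For a gate or input $f$, let $c_f\leq2^s$ be the number of paths from $f$ to the output. Denote the two inputs of a gate $f$ by $f',f''$. On $X_+\times X_-$ the outputs differ, so that
$$C\cdot d-1=\sum_{\text{gates }f}c_f\,(\delta_{f'}+\delta_{f''}-\delta_f)+\sum_{i=1}^w(C-c_i)\,\delta_i .$$
Now apply \eqref{eq:gate} and subadditivity.
\end{proof}

For an arbitrary table one can do much better than with a circuit.

\begin{proposition}\label{prop:table}
Let $\lambda$ be a multiple of $4$, let $q=2^{\lambda/4}$, and let $F\colon\{0,1\}^\lambda\to\{\pm1\}$ be any function. Then the matrix $E:=3q\cdot d-\delta_F$ on $\{0,1\}^\lambda\times\{0,1\}^\lambda$ satisfies
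$$\nn(E)\leq3q^2\qquad\text{and}\qquad\psd(E)\leq6q.$$
\end{proposition}

Note that the table $F$ has $q^4$ entries.

\begin{proof}
Put $Q=\{0,1\}^{\lambda/4}$, and let $\mathcal S$ be the space of real functions on $Q\times Q$ of the form $\phi(a)+\psi(b)$. Its dimension is at most $2q$. We first claim: if $\gamma\colon Q\times Q\to[-1,1]$ vanishes at $p_0=(a_0,b_0)$, then
$$p\ \mapsto\ 3q\cdot d(p_0,p)-\gamma(p)$$
is a sum of squares of elements of $\mathcal S$.

To see this, set $c(a,b)=\gamma(a,b)-\gamma(a,b_0)-\gamma(a_0,b)$. Then $|c|\leq3$, and $c(a,b)=0$ if $a=a_0$ or $b=b_0$. Let $e_\alpha,e'_\beta\in\mathcal S$ be the indicator functions of $a=\alpha$ and of $b=\beta$. We have
$$-c=\sum_{\alpha,\beta\in Q}\frac{|c(\alpha,\beta)|}2\Big(\big(e_\alpha-\operatorname{sgn}(c(\alpha,\beta))\,e'_\beta\big)^2-e_\alpha-e'_\beta\Big).$$
So the function in the claim is a sum of squares from $\mathcal S$ plus $\phi(a)+\psi(b)$, where
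$$\phi(a)=3q\cdot d(a_0,a)-\gamma(a,b_0)-\frac12\sum_{\beta\in Q}|c(a,\beta)|$$
and $\psi$ is defined symmetrically. Now $\phi(a_0)=0$, and $\phi(a)\geq3q-1-3q/2\geq0$ for $a\neq a_0$. Hence $\phi$ is the square of $\sqrt\phi\in\mathcal S$, and likewise for $\psi$. This proves the claim.

Now split the row index into halves as $u=(p,t)$, and the column index as $u'=(p',t')$. With $\sigma=F(u)$ we have $\delta_F(u,u')=\sigma\cdot(F(u)-F(u'))/2$, and hence $E=E_1+E_2$ with
\begin{align*}
E_1(u,u')&=3q\cdot d(p,p')-\tfrac\sigma2\big(F(p,t)-F(p',t)\big),\\
E_2(u,u')&=3q\cdot d(t,t')-\tfrac\sigma2\big(F(p',t)-F(p',t')\big).
\end{align*}
Each row of $E_1$ depends only on $p'$, and is a function as in the claim, with $p_0=p$. By Remark~\ref{rem:basic}, $E_1$ has nonnegative rank at most $q^2$ and psd rank at most $2q$. Split the rows of $E_2$ into two blocks according to $\sigma$. Within a block, each column depends only on $t$, and is a function as in the claim, with $p_0=t'$. So each block obeys the same bounds as $E_1$, and subadditivity concludes the proof.
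\end{proof}

\subsection{From factorisations to classifiers}\label{ssec:lower}

The next result shows that the exponents in Proposition~\ref{prop:table} are the right ones. We treat both ranks at once, by setting $e=r$ for the nonnegative rank and $e=r^2$ for the psd rank.

\begin{proposition}\label{prop:count}
There is an absolute constant $c_0$ with the following property. For all $w,N,C,r$ and either of the two ranks, there is a set $\mathcal H$ of classifiers with
$$\log|\mathcal H|\leq c_0\,(w+e)^2\log(2CNwe),$$
such that the following holds for all lists $X_\pm$ as in Definition~\ref{def:hamming}. If their Hamming matrix satisfies $\nn^{1/(4N)}(M)\leq r$, or $\psd^{1/(4N)}(M)\leq r$, respectively, then some $h\in\mathcal H$ separates the lists.
\end{proposition}

It is important that $\mathcal H$ does not depend on the lists.

\begin{proof}
Put $\eta=1/(4N)$. Identify the real diagonal matrices, or the Hermitian matrices, of size $r$ with Euclidean space $\R^e$ via the trace inner product. Let $\mathcal C\subseteq\R^e$ be the cone of psd elements. By assumption there are $A_x,B_y\in\mathcal C$ with $|\langle A_x,B_y\rangle-M_{xy}|\leq\eta$.

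With $P=\sum_xA_x$, replace $A_x$ by $P^{-1/2}A_xP^{-1/2}$ and $B_y$ by $P^{1/2}B_yP^{1/2}$, where the inverse is taken on the range of $P$. This preserves the inner products, and afterwards the Euclidean norms satisfy
$$\|A_x\|\leq\sqrt r\leq e,\qquad\|B_y\|\leq\tr B_y=\sum_x\langle A_x,B_y\rangle\leq NCw.$$

For $y\in X_-$, the function $\ell_y(z):=C\cdot d(z,y)-1$ is affine in $z$. Consider the vectors $(\ell_y,B_y)\in\R^{w+1}\times\R^e$, and choose among them a basis of their span of maximal volume, indexed by $y_1,\ldots,y_t$. Then $t\leq\min(N,w+1+e)$, and by Cramer's rule every $y\in X_-$ satisfies
\begin{equation}\label{eq:cramer}
(\ell_y,B_y)=\sum_{i=1}^tc_i\,(\ell_{y_i},B_{y_i})\qquad\text{with all }|c_i|\leq1.
\end{equation}
Round $B_{y_i}$ to a point $\widetilde B_i\in(\eta/e^2)\,\mathbb Z^e$ at distance at most $\eta/e$. Define $h(z)=+1$ if and only if there is some $A\in\mathcal C$ with $\|A\|\leq e$ and
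$$|\ell_{y_i}(z)-\langle A,\widetilde B_i\rangle|\leq2\eta\qquad\text{for }i=1,\ldots,t.$$

For $x\in X_+$ the choice $A=A_x$ shows that $h(x)=+1$. Suppose that $h(y)=+1$ for some $y\in X_-$. Then $|\ell_{y_i}(y)-\langle A,B_{y_i}\rangle|\leq3\eta$ for all $i$, and \eqref{eq:cramer} gives
$$-1=\ell_y(y)\geq\langle A,B_y\rangle-3\eta t\geq-\tfrac34,$$
a contradiction. So $h$ separates the lists.

Finally, $h$ is determined by at most $w+1+e$ pairs $(y_i,\widetilde B_i)$, each described by $w+O(e\log(2CNwe))$ bits. Let $\mathcal H$ consist of all classifiers with such a description.
\end{proof}

\section{Hardness of approximation}\label{sec:hard}

We describe the reduction in Section~\ref{ssec:red}. We analyse it for satisfiable instances in Section~\ref{ssec:yes}, and for instances of small value in Section~\ref{ssec:no}. The main result follows in Section~\ref{ssec:main}, and polynomial factors are obtained in Section~\ref{ssec:crypto}.

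\subsection{The reduction}\label{ssec:red}

\begin{definition}\label{def:csp}
(i) A \emph{constraint system} $\Psi$ of arity $D$ consists of a set of variables, an alphabet $\Sigma$, and $m$ constraints. Constraint $j$ is given by distinct variables $v_{j1},\ldots,v_{jD}$ and a list of $T\geq1$ accepted tuples
$$(\alpha_{j\tau1},\ldots,\alpha_{j\tau D})\in\Sigma^D\qquad(\tau=1,\ldots,T),$$
possibly with repetitions. We assume that $m$ is a power of two, and that every variable and every symbol occurs somewhere.

(ii) The \emph{size} of $\Psi$ is $S:=mDT$. Its \emph{value} $\val(\Psi)$ is the largest fraction of constraints that are satisfied by one assignment of symbols to the variables.
\demo\end{definition}

We use the following theorem of Dinur, Fischer, Kindler, Raz and Safra.

\begin{theorem}[\cite{DFKRS}]\label{thm:pcp}
For every $\beta<1$ there are a constant $D$ and a polynomial-time reduction from Boolean formulas of sufficiently large length $\nu$ to constraint systems of arity $D$, with the following properties. Satisfiable formulas are mapped to systems of value $1$, and unsatisfiable ones to systems of value at most $2^{-(\log\nu)^\beta}$.
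\end{theorem}

The verifier in \cite{DFKRS} reads $O(\log\nu)$ bits, so its accepted tuples can be listed in polynomial time. The conventions of Definition~\ref{def:csp} are met by adding dummy variables and repeating tuples and constraints. This changes the value by at most a factor of $2$, which is absorbed by starting from a larger $\beta$. If some constraint accepts no tuple, the formula is recognised as unsatisfiable at once, and we disregard this case. By repeating constraints we may also assume $S\geq\nu$.

The idea of the construction is as follows. Each pair of a variable and a symbol receives a random table. An example hides a secret sign once for every accepted tuple of one constraint, using the tables of that tuple as keys. Whoever knows a satisfying assignment needs to remember only one table per variable in order to recover all secrets. If the value is small, many more tables are needed.

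\begin{construction}\label{const:main}
Let $\Psi$ be a constraint system of size $S$.

(i) \emph{Addresses.} Let $L$ be the least power of two with $L\geq S^{12}$. A variable $v$ that occurs in $n_v$ constraints receives a set $U_v$ of $L\cdot2^{\lceil\log n_v\rceil}$ addresses. These sets are disjoint, and their union has at most $2mDL$ elements. We regard it as a subset of $\{0,1\}^\lambda$, where $\lambda$ is the least multiple of $4$ with $2^\lambda\geq2mDL$. Put
$$q:=2^{\lambda/4},\qquad k:=\lceil\log T\rceil+8,\qquad C:=3qDk\lambda+1,\qquad N:=Sq^4.$$
Then $2mDL\leq q^4\leq32mDL$ and $q\geq S^3$, while $k$ and $\lambda$ are $O(\log S)$.

(ii) \emph{Tables.} For every variable $v$ and symbol $\alpha$, choose a table
$$f_{v,\alpha}\colon U_v\to\{\pm1\}$$
uniformly and independently at random. We denote the collection of all tables by $f$.

(iii) \emph{Examples.} A random example with label $b\in\{\pm1\}$ is generated as follows. Choose a constraint $j$ uniformly. For all $\tau\leq T$, $i\leq D$ and $\kappa\leq k$, choose an address $u_{\tau i\kappa}\in U_{v_{ji}}$ uniformly and independently. Put
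$$p_\tau:=\prod_{i=1}^D\prod_{\kappa=1}^kf_{v_{ji},\alpha_{j\tau i}}(u_{\tau i\kappa}),\qquad s_\tau:=b\cdot p_\tau .$$
The example is $\big(j,(u_{\tau i\kappa}),(s_\tau)\big)$, written as a binary string of length
$$w:=\log m+T(Dk\lambda+1).$$

(iv) \emph{The matrix.} Let $X_+$ and $X_-$ consist of $N$ independent examples with label $+1$ and $-1$, respectively. No string occurs in both lists, since for fixed $f$ an example determines its label. We let $M$ be the Hamming matrix of these lists, with the constant $C$ from (i).
\demo\end{construction}

The construction takes randomised polynomial time. For large $S$ we have $Cw\leq N$, so the entries of $M$ lie in $\{1,\ldots,N\}$. In the rest of this section, $S$ is assumed to exceed a suitable absolute constant.

\subsection{Satisfiable systems}\label{ssec:yes}

\begin{proposition}\label{prop:yes}
If $\val(\Psi)=1$, then every outcome of Construction~\ref{const:main} satisfies
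$$\nn(M)\leq4Dk\,q^2\qquad\text{and}\qquad\psd(M)\leq7Dk\,q.$$
\end{proposition}
\begin{proof}
Fix a satisfying assignment $a$. Let $\tau(j)$ be the index of an accepted tuple of constraint $j$ that agrees with $a$. Merge the tables $f_{v,a(v)}$ into a single function $F$ on the addresses, and extend it arbitrarily to $\{0,1\}^\lambda$.

For an example $x$ with constraint $j$, let $s(x):=s_{\tau(j)}$, and let $u_1(x),\ldots,u_{Dk}(x)$ be the addresses $u_{\tau(j)i\kappa}$ in a fixed order. The label of $x$ is then
\begin{equation}\label{eq:label}
s(x)\prod_{t=1}^{Dk}F(u_t(x)).
\end{equation}
Call $s$ and the $Dk\lambda$ coordinates of $u_1,\ldots,u_{Dk}$ the \emph{selected bits}. Each of them is a coordinate of $x$ whose position depends only on $j$. Write $d_t(x,y):=d(u_t(x),u_t(y))$. By the choice of $C$ we have, on $X_+\times X_-$,
\begin{align*}
M={}&(d-\delta_s)+3q\sum_{t}\ \sum_{\theta\text{ bit of }u_t}(d-\delta_\theta)\\
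&+\sum_t\big(3q\cdot d_t-\delta_{F\circ u_t}\big)\\
&+\Big(\delta_s+\sum_t\delta_{F\circ u_t}-1\Big).
\end{align*}
We bound the three lines separately.

Let $\theta$ be a selected bit. Divide the matrix $d-\delta_\theta$ into $m^2$ blocks, according to the constraints $j$ of the row and $j'$ of the column. If $j=j'$, then $\delta_\theta$ is one of the $\delta_i$ on this block, and $d-\delta_\theta$ is the sum of the others. If $j\neq j'$, then some $\delta_{i_0}$ equals $1$ on the whole block, and
$$d-\delta_\theta=\sum_{i\neq i_0}\delta_i+(1-\delta_\theta).$$
In both cases the block has nonnegative rank at most $2w$. So the first line has nonnegative rank at most $2wm^2(Dk\lambda+1)$.

Each summand in the second line arises from the matrix $E$ of Proposition~\ref{prop:table} by deleting and repeating rows and columns. It has nonnegative rank at most $3q^2$ and psd rank at most $6q$.

For the third line, put $\pi_0=s$ and $\pi_t=\pi_{t-1}\cdot(F\circ u_t)$. By \eqref{eq:label} we have $\delta_{\pi_{Dk}}=1$ on $X_+\times X_-$. The third line thus equals
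$$\sum_t\big(\delta_{\pi_{t-1}}+\delta_{F\circ u_t}-\delta_{\pi_t}\big),$$
and has nonnegative rank at most $4Dk$ by \eqref{eq:gate}.

Finally, $2wm^2(\lambda+1)+4=O(S^2\log^3S)$ is at most $q$. The first and third lines together therefore contribute at most $Dkq$ to either rank.
\end{proof}

\subsection{Systems of small value}\label{ssec:no}

Throughout this section we assume
\begin{equation}\label{eq:g}
\val(\Psi)\leq\frac1{10\,g^D}\quad\text{for some }g\geq1,\qquad\text{and put}\quad B:=\frac{g\,mDL}{80}.
\end{equation}
Since $\val(\Psi)\geq1/m$, we have $g\leq S$, and hence $N\geq2B$. For a classifier $h$ and fixed tables $f$, let $\err_f(h)$ be the probability that $h$ errs on a random example with a uniformly random label.

\begin{proposition}\label{prop:tables}
For every fixed classifier $h$ we have
$$\Pr_f\big[\err_f(h)<\tfrac13\big]<2^{-B}.$$
\end{proposition}
\begin{proof}
Let $\mathcal E$ be the event in question, and suppose that $\Pr[\mathcal E]\geq2^{-B}$. We construct a distribution $\mu$ supported on $\mathcal E$ under which the average of $\err_f(h)$ is at least $1/3$. This is a contradiction.

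\emph{Step 1: fixing the known tables.} We use a density argument in the style of \cite{GLMWZ}. For a set $K$ of pairs $(v,\alpha)$, write $\|K\|=\sum_{(v,\alpha)\in K}|U_v|$. Choose $K$, and values $\varphi$ for the tables in $K$, so as to maximise
$$2^{-\|K\|/8}\,\Pr\big[\mathcal E\mid f_K=\varphi\big].$$
Comparison with $K=\emptyset$ shows that $\|K\|\leq8B$. Let $\mu$ be the uniform distribution on those $f\in\mathcal E$ with $f_K=\varphi$. For $(v,\alpha)\notin K$ and any table $\psi$, maximality gives
\begin{equation}\label{eq:dense}
\begin{aligned}
\mu[f_{v,\alpha}=\psi]&=2^{-|U_v|}\,\frac{\Pr[\mathcal E\mid f_K=\varphi,\ f_{v,\alpha}=\psi]}{\Pr[\mathcal E\mid f_K=\varphi]}\\
&\leq2^{-|U_v|}\cdot2^{|U_v|/8}.
\end{aligned}
\end{equation}

\emph{Step 2: few constraints are covered.} Call constraint $j$ \emph{covered} if there is some $\tau$ with $(v_{ji},\alpha_{j\tau i})\in K$ for all $i$. Let $l_v$ be the number of symbols $\alpha$ with $(v,\alpha)\in K$. Since $|U_v|\geq n_vL$, we have
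$$\sum_{j=1}^m\sum_{i=1}^Dl_{v_{ji}}=\sum_vn_vl_v\leq\frac{8B}L=\frac{g\,mD}{10}.$$
So at most one tenth of the constraints have $\sum_il_{v_{ji}}>gD$.

Now assign to each variable with $l_v>0$ one of its $l_v$ symbols, uniformly and independently, and assign the other variables arbitrarily. A covered constraint with $\sum_il_{v_{ji}}\leq gD$ is satisfied with probability at least $\prod_il_{v_{ji}}^{-1}\geq g^{-D}$, by the inequality of arithmetic and geometric means. The fraction of such constraints is thus at most $g^D\val(\Psi)\leq1/10$. Altogether, at most one fifth of the constraints are covered.

\emph{Step 3: the other constraints hide the label.} Fix a constraint $j$ that is not covered. For a choice $u$ of all addresses, let $P_u$ be the distribution of $(p_1,\ldots,p_T)\in\{\pm1\}^T$ when $f$ is drawn from $\mu$. Its Fourier coefficients are
$$\widehat P_u(I)=\E_{f\sim\mu}\prod_{\tau\in I}p_\tau\qquad(I\subseteq\{1,\ldots,T\}).$$
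Let $f,f'$ be independent samples from $\mu$, and put
$$\rho_{v,\alpha}:=\frac1{|U_v|}\sum_{z\in U_v}f_{v,\alpha}(z)f'_{v,\alpha}(z),\qquad R_\tau:=\prod_{i=1}^D\big(\rho_{v_{ji},\alpha_{j\tau i}}\big)^k.$$
The addresses are independent, so $\E_u\widehat P_u(I)^2=\E_{f,f'}\prod_{\tau\in I}R_\tau$. Summing over $I$ gives
\begin{equation}\label{eq:fourier}
\E_u\sum_{I\neq\emptyset}\widehat P_u(I)^2=\E_{f,f'}\prod_{\tau=1}^T(1+R_\tau)-1.
\end{equation}
For $(v,\alpha)\notin K$ and fixed $f'$, Hoeffding's inequality and \eqref{eq:dense} yield
$$\mu\big[|\rho_{v,\alpha}|>\tfrac12\big]\leq2^{|U_v|/8}\cdot2\exp(-|U_v|/8)\leq2\exp(-L/30).$$
As $j$ is not covered, each $R_\tau$ involves a pair outside $K$. So, except with probability $2T\exp(-L/30)$, we have $|R_\tau|\leq2^{-k}$ for all $\tau$. Since always $|R_\tau|\leq1$, the quantity \eqref{eq:fourier} is at most
$$(1+2^{-k})^T-1+2^T\cdot2T\exp(-L/30)\leq\tfrac1{100},$$
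where we have used $2^k\geq256\,T$ and $L\geq S^{12}\geq T^{12}$.

By Parseval's identity and the Cauchy--Schwarz inequality, the $\ell_1$-distance between $P_u$ and the uniform distribution is at most $1/10$ on average over $u$. The same holds for the distribution of $(-p_1,\ldots,-p_T)$. Hence, for $f\sim\mu$ and given $j$, the examples with label $+1$ and those with label $-1$ have total variation distance at most $1/10$. On such a constraint, $h$ errs with probability at least $9/20$.

By Step 2, we conclude that $\E_{f\sim\mu}\err_f(h)\geq\frac45\cdot\frac9{20}>\frac13$.
\end{proof}

\begin{proposition}\label{prop:no}
There is an absolute constant $c>0$ such that, under \eqref{eq:g}, with probability at least $3/4$ we have both
$$\nn^{1/(4N)}(M)\geq c\,q^2\Big(\frac g{\log S}\Big)^{1/2}\quad\text{and}\quad\psd^{1/(4N)}(M)\geq c\,q\Big(\frac g{\log S}\Big)^{1/4}.$$
\end{proposition}
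\begin{proof}
Fix a classifier $h$. If $\err_f(h)\geq1/3$, then $h$ errs with probability at least $1/3$ on one of the two labels. It then separates $X_+$ and $X_-$ with probability at most $(2/3)^N\leq2^{-B}$. By Proposition~\ref{prop:tables}, the overall probability that $h$ separates the lists is at most $2\cdot2^{-B}$.

Put $e_0=c_1q^2(g/\log S)^{1/2}$, with a small absolute constant $c_1>0$. For large $S$ we have $w\leq e_0$, and the numbers $C,N,w,e_0$ are bounded by a fixed power of $S$. Apply Proposition~\ref{prop:count} to the nonnegative rank with $r=\lfloor e_0\rfloor$, and to the psd rank with $r=\lfloor\sqrt{e_0}\rfloor$. Both sets of classifiers satisfy
$$\log|\mathcal H|=O(e_0^2\log S)=O(c_1^2\,g\,q^4).$$
On the other hand $B\geq g\,q^4/2560$, so for $c_1$ small enough we get $\log|\mathcal H|\leq B-4$. The two sets do not depend on the random choices in Construction~\ref{const:main}. By a union bound, with probability at least $3/4$ none of their members separates the lists. In that case the two approximate ranks exceed $e_0$ and $\sqrt{e_0}$, respectively.
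\end{proof}

\subsection{The main result}\label{ssec:main}

\begin{theorem}[Main result]\label{thm:main}
Let $\epsilon>0$ and $\gamma(N)=2^{(\log N)^{1-\epsilon}}$. If the nonnegative rank or the psd rank has a $\gamma$-approximation, then $\NP=\ZPP$. This holds even if the input is restricted to $N\times N$ matrices with entries in $\{1,\ldots,N\}$.
\end{theorem}

Our upper bounds use real matrices and our lower bounds hold for complex ones. The theorem therefore also covers the real psd rank.

\begin{proof}
We may assume $\epsilon<1$. Choose $\beta$ with $1-\epsilon<\beta<1$. Given a formula of length $\nu$, apply Theorem~\ref{thm:pcp} and then Construction~\ref{const:main}. Then $D$ is constant and $S,N\leq\nu^{O(1)}$. Let $r_0$ be the upper bound from Proposition~\ref{prop:yes} for the rank under consideration.

If the formula is satisfiable, the rank of $M$ is at most $r_0$, so the algorithm always returns a number $R\leq\gamma(N)\,r_0$.

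If it is unsatisfiable, then \eqref{eq:g} holds with $g=\big(2^{(\log\nu)^\beta}/10\big)^{1/D}$. By Proposition~\ref{prop:no}, with probability at least $3/4$ we have
$$\frac R{r_0}\ \geq\ \frac c{7Dk}\Big(\frac g{\log S}\Big)^{1/4}\ \geq\ 2^{\Omega((\log\nu)^\beta)}\ >\ \gamma(N)$$
for large $\nu$.

Comparing $R$ with $\gamma(N)\,r_0$ thus decides satisfiability in randomised polynomial time, and never rejects a satisfiable formula. So $\NP\subseteq\mathsf{coRP}$. Taking complements gives $\mathsf{coNP}\subseteq\mathsf{RP}\subseteq\NP$, whence $\NP=\mathsf{coNP}=\mathsf{RP}=\mathsf{coRP}=\ZPP$.
\end{proof}

\begin{remark}\label{rem:gap}
(i) The proof gives a gap statement that we will use again. For every $\beta'<1$, the reduction can be made to produce numbers $r_0,r_1$ with $r_1/r_0\geq2^{(\log N)^{\beta'}}$ such that the rank of $M$ is at most $r_0$ for satisfiable formulas, while for unsatisfiable ones the approximate rank is at least $r_1$ with probability at least $3/4$.

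(ii) The factor is limited only by Theorem~\ref{thm:pcp}. If that theorem holds with constant arity and value $\nu^{-\Omega(1)}$, as conjectured in \cite{BGLR}, then the same proof gives a factor $N^{\Omega(1)}$.
\demo\end{remark}

\subsection{Polynomial factors}\label{ssec:crypto}

Under a standard cryptographic assumption, the inequalities of Section~\ref{sec:ineq} give polynomial factors directly, by the argument of Razborov and Rudich \cite{RR}.

\begin{theorem}\label{thm:crypto}
Assume that one-way functions exist, and let $\epsilon>0$. Then the nonnegative rank has no $N^{1/2-\epsilon}$-approximation, and the psd rank has no $N^{1/4-\epsilon}$-approximation.
\end{theorem}
\begin{proof}
By \cite{HILL,GGM} there is a pseudorandom function family. That is, for keys of length $\nu$ there are functions $\{0,1\}^\nu\to\{\pm1\}$, computed by circuits with $s=\nu^a$ gates for a constant $a\geq1$, which no probabilistic polynomial-time oracle algorithm distinguishes from a uniformly random function. Fix a large constant $b$, and put $w=\lceil b\log\nu\rceil$ and $N=2^w$, so that $s\leq N^{a/b}$.

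Suppose that a $\gamma$-approximation as in the statement exists. Given an oracle, let $h$ be its restriction to the first $w$ input bits, the others being zero. Query all values of $h$, and accept if $h$ is constant. Otherwise, fill up $h^{-1}(1)$ and $h^{-1}(-1)$ to lists of length $N$ by repetitions, and form their Hamming matrix with $C=2^s$. Accept if the approximation returns at most $\gamma(N)(4s+2w)$.

By Proposition~\ref{prop:circuit}, a member of the family is always accepted. Now let $h$ be uniformly random, and put $e_0=c_2\sqrt{N/s}$ with a small constant $c_2>0$. For $e\leq e_0$, the sets from Proposition~\ref{prop:count} have at most $2^{N/2}$ elements, and only $h$ itself separates the lists. So with probability $1-o(1)$, the approximate nonnegative rank exceeds $e_0$ and the approximate psd rank exceeds $\sqrt{e_0}$. If $b$ is large enough, then
$$e_0>N^{1/2-\epsilon}(4s+2w)\qquad\text{and}\qquad\sqrt{e_0}>N^{1/4-\epsilon}(4s+2w)$$
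for all large $\nu$. So $h$ is rejected with probability $1-o(1)$, contradicting pseudorandomness.
\end{proof}

\section{Applications to invariant decompositions}\label{sec:complex}

We now return to the setting of \cite{DHN}, and recall what we need from it. A weighted simplicial complex $\Omega$ on the vertices $0,\ldots,n$ has a multiset $\widetilde{\mathcal F}$ of facets, and $\widetilde{\mathcal F}_i$ denotes those that contain $i$. It is \emph{connected} if any two vertices are joined by a chain of facets. An action of a finite group $G$ on $\Omega$ consists of compatible actions on the vertices and on $\widetilde{\mathcal F}$. It is \emph{free} if the latter action is free.

\begin{definition}[\cite{DHN}]
(i) An \emph{$(\Omega,G)$-decomposition} of a tensor $v$ is an expression
$$v=\sum_{\alpha\colon\widetilde{\mathcal F}\to\mathcal I}v^{[0]}_{\alpha|_0}\otimes\cdots\otimes v^{[n]}_{\alpha|_n},$$
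where $\alpha|_i$ is the restriction of $\alpha$ to $\widetilde{\mathcal F}_i$, and $v^{[gi]}_{\beta\circ g^{-1}}=v^{[i]}_\beta$ for all $g,i,\beta$. The least possible $|\mathcal I|$ is $\rk_{(\Omega,G)}(v)$.

(ii) For an operator $\sigma$, requiring all local factors to be psd defines $\sep_{(\Omega,G)}(\sigma)$. The least $\rk_{(\Omega,G)}(\xi)$ with $\xi^*\xi=\sigma$, where the local factors of $\xi$ may be rectangular, is $\puri_{(\Omega,G)}(\sigma)$.
\demo\end{definition}

We omit $G$ if it is trivial. For connected $\Omega$, the following facts are proved in \cite[Sections 3--5]{DHN}.
\begin{itemize}
\item[(a)] $\rk_\Omega$ and $\sep_\Omega$ are subadditive.
\item[(b)] If the action is free and $v$ is invariant, then $\rk_{(\Omega,G)}(v)\leq|G|\rk_\Omega(v)$, and likewise for the separable rank.
\item[(c)] The separable and the purification rank of a diagonal operator equal the nonnegative and the psd $(\Omega,G)$-rank of its diagonal. On a single edge without group action, these are the ranks of Definition~\ref{def:ranks}.
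\end{itemize}

\begin{corollary}\label{cor:complex}
Fix a connected complex $\Omega$ with at least two vertices, a free action of $G$ on $\Omega$, and $\epsilon>0$. Let $\mathrm{rk}$ stand for $\sep_{(\Omega,G)}$ or $\puri_{(\Omega,G)}$. Unless $\NP=\ZPP$, there is no polynomial-time algorithm which, given an invariant diagonal state $\sigma$ with rational entries and local dimension $N'$, returns a number $R$ with
$$\min\big\{\mathrm{rk}(\sigma'):\|\sigma'-\sigma\|_1\leq(N')^{-5}\big\}\ \leq\ R\ \leq\ 2^{(\log N')^{1-\epsilon}}\,\mathrm{rk}(\sigma).$$
\end{corollary}

The left hand side is the approximate rank in trace norm studied in \cite{DKN}. By (c), the corollary includes the nonnegative and the psd $(\Omega,G)$-rank of nonnegative tensors.

\begin{proof}
Let $t$ be the least number of facets, counted with multiplicity, whose removal disconnects vertex $0$ from vertex $1$. Menger's theorem, applied to the incidence graph of vertices and facets, gives $t$ chains of facets from $0$ to $1$ that have no facet in common.

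Take $M$ and $r_0,r_1$ from Remark~\ref{rem:gap} (i), and put $Z=\sum_{x,y}M_{xy}\leq N^3$. Let every local space be $\C^N\otimes\C^{n+1}$, and write $P_{x,i}$ for the projection onto the basis vector with index $(x,i)$. Define
$$\sigma_0=\frac1Z\sum_{x,y}M_{xy}\,P_{x,0}\otimes P_{y,1}\otimes P_{1,2}\otimes\cdots\otimes P_{1,n},\qquad\sigma=\frac1{|\bar G|}\sum_{g\in\bar G}g\cdot\sigma_0,$$
where $\bar G$ is the group of vertex permutations induced by $G$. Then $\sigma$ is an invariant diagonal state with $N'=(n+1)N$.

Assume that the relevant rank of $M$ is at most $r_0$. By (c), this gives a separable decomposition or a purification between the vertices $0$ and $1$ with one index of range $r_0$. Write this index as $t$ digits of range $\lceil r_0^{1/t}\rceil$, and pass each digit along its own chain. This is done by including Kronecker deltas in the local factors at the intermediate vertices. The indices of the unused facets are fixed in the same way. So the corresponding $\Omega$-rank of $\sigma_0$ is at most $\lceil r_0^{1/t}\rceil$.

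In the separable case, (a) and (b) now give
\begin{equation}\label{eq:upper}
\mathrm{rk}(\sigma)\leq|G|^2\lceil r_0^{1/t}\rceil.
\end{equation}
In the purification case, choose the purification $\xi_0$ of $\sigma_0$ with equal local target spaces, and such that it acts on the factor $\C^{n+1}$ at vertex $i$ as the projection onto the $i$-th basis vector. The operators $g\cdot\xi_0$ with $g\in\bar G$ then have orthogonal ranges. So $|\bar G|^{-1/2}\sum_gg\cdot\xi_0$ is an invariant purification of $\sigma$, and \eqref{eq:upper} again follows from (a) and (b).

Conversely, let $\|\sigma'-\sigma\|_1\leq N^{-5}$ and $\mathrm{rk}(\sigma')=r$. Define
$$M'_{xy}:=Z\,|\bar G|\,\tr\big(\sigma'\cdot P_{x,0}\otimes P_{y,1}\otimes P_{1,2}\otimes\cdots\otimes P_{1,n}\big).$$
Then $|M'_{xy}-M_{xy}|\leq|\bar G|N^{-2}\leq1/(4N)$ for large $N$. Divide the vertices into two sides along a minimal cut between $0$ and $1$, and sum over all indices except those of the $t$ facets in the cut. This writes $\sigma'$, or its purification, as a sum of $r^t$ products across the cut. In the separable case we obtain a nonnegative factorisation of $M'$ of size $r^t$. In the purification case, the Gram matrices on the two sides give a psd factorisation of size $r^t$.

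So if the approximate rank of $M$ is at least $r_1$, then $R\geq r_1^{1/t}$. The ratio of this bound to \eqref{eq:upper} is at least $2^{(\log N)^{\beta'}/t}/(2|G|^2)$. For $\beta'>1-\epsilon$ and large $N$ it exceeds $2^{(\log N')^{1-\epsilon}}$, and we conclude as in Theorem~\ref{thm:main}.
\end{proof}

\section{Conclusions and Outlook}\label{sec:outlook}

We have determined, up to logarithmic factors, how large a table a positive factorisation can store: about $r^2$ entries in the nonnegative case and $r^4$ in the psd case (Propositions~\ref{prop:table} and~\ref{prop:count}). From this we have deduced that neither rank can be approximated within an almost polynomial factor unless $\NP=\ZPP$ (Theorem~\ref{thm:main}), nor within the factors $N^{1/2-\epsilon}$ and $N^{1/4-\epsilon}$ if one-way functions exist (Theorem~\ref{thm:crypto}). The first result holds for the positive ranks on every connected complex with a free group action (Corollary~\ref{cor:complex}). The obstacle is thus positivity itself: it is present on a single edge, where the unconstrained rank is found by Gaussian elimination.

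Several questions remain. Our reduction is randomised, and we do not know how to replace the assumption $\NP\neq\ZPP$ by $\mathsf P\neq\NP$. We have also not obtained a polynomial factor from a worst-case assumption of this kind; by Remark~\ref{rem:gap} (ii), a stronger PCP theorem would provide one.

The perturbations that we allow are inverse polynomial. It would be interesting to know whether the problem becomes easier for a constant error in trace norm.

Finally, our method does not cover actions that are not free, and in particular not the completely positive rank. Nor does it say anything about ranks without positivity constraints, such as the tensor rank. Positivity enters in Proposition~\ref{prop:count}, through the inequality $\langle A,B_y\rangle\geq0$, and a different idea seems to be needed in its absence.

\begin{thebibliography}{99}

\bibitem{AGKM} S.~Arora, R.~Ge, R.~Kannan and A.~Moitra, \emph{Computing a nonnegative matrix factorization -- provably}, Proc.\ STOC (2012).

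\bibitem{BGLR} M.~Bellare, S.~Goldwasser, C.~Lund and A.~Russell, \emph{Efficient probabilistically checkable proofs and applications to approximation}, Proc.\ STOC (1993).

\bibitem{BDP} J.~Bri\"et, D.~Dadush and S.~Pokutta, \emph{On the existence of 0/1 polytopes with high semidefinite extension complexity}, Math.\ Program.\ 153 (2015).

\bibitem{CHHK} P.~Chalermsook, S.~Heydrich, E.~Holm and A.~Karrenbauer, \emph{Nearly tight approximability results for minimum biclique cover and partition}, Proc.\ ESA (2014).

\bibitem{DHN} G.~De las Cuevas, M.~Hoogsteder Riera and T.~Netzer, \emph{Tensor decompositions on simplicial complexes with invariance}, arXiv preprint (2019).

\bibitem{DKN} G.~De las Cuevas, A.~Klingler and T.~Netzer, \emph{Approximate tensor decompositions: disappearance of many separations}, arXiv:2004.10219.

\bibitem{DSPC} G.~De las Cuevas, N.~Schuch, D.~P\'erez-Garc\'ia and J.~I.~Cirac, \emph{Purifications of multipartite states: limitations and constructive methods}, arXiv:1308.1914.

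\bibitem{DFKRS} I.~Dinur, E.~Fischer, G.~Kindler, R.~Raz and S.~Safra, \emph{PCP characterizations of NP: toward a polynomially-small error-probability}, Comput.\ Complexity 20 (2011).

\bibitem{FGPRT} H.~Fawzi, J.~Gouveia, P.~A.~Parrilo, R.~Z.~Robinson and R.~R.~Thomas, \emph{Positive semidefinite rank}, Math.\ Program.\ 153 (2015).

\bibitem{GGM} O.~Goldreich, S.~Goldwasser and S.~Micali, \emph{How to construct random functions}, J.\ ACM 33 (1986).

\bibitem{GJW} M.~G\"o\"os, R.~Jain and T.~Watson, \emph{Extension complexity of independent set polytopes}, SIAM J.\ Comput.\ 47 (2018).

\bibitem{GLMWZ} M.~G\"o\"os, S.~Lovett, R.~Meka, T.~Watson and D.~Zuckerman, \emph{Rectangles are nonnegative juntas}, SIAM J.\ Comput.\ 45 (2016).

\bibitem{GPT} J.~Gouveia, P.~A.~Parrilo and R.~R.~Thomas, \emph{Lifts of convex sets and cone factorizations}, Math.\ Oper.\ Res.\ 38 (2013).

\bibitem{HILL} J.~H\aa stad, R.~Impagliazzo, L.~A.~Levin and M.~Luby, \emph{A pseudorandom generator from any one-way function}, SIAM J.\ Comput.\ 28 (1999).

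\bibitem{Hi} S.~Hirahara, \emph{NP-hardness of learning programs and partial MCSP}, Proc.\ FOCS (2022).

\bibitem{Hr} P.~Hrube\v{s}, \emph{On $\epsilon$-sensitive monotone computations}, Comput.\ Complexity 29 (2020).

\bibitem{HT} P.~Hrube\v{s} and N.~Talebanfard, \emph{On the extension complexity of polytopes separating subsets of the Boolean cube}, Discrete Comput.\ Geom.\ 70 (2023).

\bibitem{JSWZ} R.~Jain, Y.~Shi, Z.~Wei and S.~Zhang, \emph{Efficient protocols for generating bipartite classical distributions and quantum states}, IEEE Trans.\ Inform.\ Theory 59 (2013).

\bibitem{KGE} M.~Kliesch, D.~Gross and J.~Eisert, \emph{Matrix product operators and states: NP-hardness and undecidability}, arXiv:1404.4466.

\bibitem{KL} P.~K.~Kothari and A.~D.~Lin, \emph{Exponential lower bounds on semidefinite programming relaxations for CSPs}, arXiv:2612.02300.

\bibitem{OA} OpenAI, \emph{Exponential PSD rank of positively shifted matching matrices}, preprint (2026), \texttt{github.com/openai/math}.

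\bibitem{RR} A.~A.~Razborov and S.~Rudich, \emph{Natural proofs}, J.\ Comput.\ System Sci.\ 55 (1997).

\bibitem{Ro} T.~Rothvo\ss, \emph{Some 0/1 polytopes need exponential size extended formulations}, Math.\ Program.\ 142 (2013).

\bibitem{Sh16} Y.~Shitov, \emph{A universality theorem for nonnegative matrix factorizations}, arXiv preprint (2016).

\bibitem{Sh17} Y.~Shitov, \emph{The complexity of positive semidefinite matrix factorization}, SIAM J.\ Optim.\ 27 (2017).

\bibitem{Va} S.~A.~Vavasis, \emph{On the complexity of nonnegative matrix factorization}, SIAM J.\ Optim.\ 20 (2009).

\bibitem{Ya} M.~Yannakakis, \emph{Expressing combinatorial optimization problems by linear programs}, J.\ Comput.\ System Sci.\ 43 (1991).

\end{thebibliography}

\end{document}
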